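\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
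\newcommand{\spt}{\operatorname{spt}}

\title{\textbf{Equidistribution of individual minimal hypersurfaces for generic metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $M^{n+1}$ be a closed connected manifold, $3\le n+1\le 7$. We prove that a $C^\infty$-generic metric on $M$ admits a sequence of connected, closed, embedded minimal hypersurfaces whose normalized area measures converge to the normalized volume measure. This removes the averaging from the equidistribution theorem of Marques, Neves and Song. We deduce it from an effective statement, valid for every metric and in every dimension $n+1\geq 3$, in which the equidistribution error and the size of the required perturbation of the metric are both $O(\om_p^{-1/4})$, where $\{\om_p\}$ is the volume spectrum. The main tool is an inequality for the phase-transition spectrum in which each member of a sweepout is measured with its own metric.
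\end{abstract}

\section{Introduction}

Let $(M^{n+1},g)$ be a closed connected Riemannian manifold and let $\{\phi_p\}$ be an orthonormal basis of Laplace eigenfunctions, ordered by eigenvalue. By the local form of Weyl's law, the averages $\frac1q\sum_{p\le q}\phi_p^2\,dv_g$ converge to the normalized volume measure. It is a finer question whether the measures $\phi_p^2\,dv_g$ converge to it individually. The quantum ergodicity theorem says that they do along a subsequence of density one, provided that the geodesic flow is ergodic (see \cite{Zel}). This article concerns the corresponding question for minimal hypersurfaces.

For the area functional, the part of the eigenvalues is played by Gromov's volume spectrum $\{\om_p\}_{p=1}^\infty$. These are the min-max values of area over $p$-sweepouts by mod $2$ cycles. They grow like $p^{\frac1{n+1}}$ \cite{Gro,Gut,MN}, and Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law
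\begin{equation}\label{e.weyl}
\lim_{p\to\infty}\om_p\,p^{-\frac1{n+1}}=a(n)\vol(M,g)^{\frac n{n+1}}.
\end{equation}
Gaspar and Guaraco \cite{GG1,GG2} developed a parallel theory for the Allen--Cahn energy. Dey showed that the resulting phase-transition spectrum coincides with the volume spectrum \cite{Dey2}, and that both satisfy a sub-additive inequality \cite{Dey1}. When $3\le n+1\le 7$, each $\om_p$ is the area of a closed embedded minimal hypersurface, counted with multiplicities. The analogy with nodal sets suggests that min-max hypersurfaces should spread evenly over $M$ as $p\to\infty$; compare \cite[Section 9]{MN}.

Irie, Marques and Neves \cite{IMN} deduced from \eqref{e.weyl} that minimal hypersurfaces are dense for generic metrics. Marques, Neves and Song \cite{MNS} then proved the analogue of the local Weyl law: a generic metric admits a sequence of connected closed embedded minimal hypersurfaces $\Si_j$ such that
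\begin{equation}\label{e.mns}
\lim_{q\to\infty}\frac{\sum_{j\le q}\int_{\Si_j}f}{\sum_{j\le q}\area(\Si_j)}=\frac1{\vol(M)}\int_Mf\qquad\text{for all }f\in C^\infty(M).
\end{equation}
The same approach has been carried out in the Allen--Cahn setting \cite{GG2} and for geodesic nets \cite{LS}. Recently De Rosa and Halavati \cite{DH} proved an anisotropic Weyl law and applied it to equidistribution in the Grassmann bundle, for hypersurfaces which are stationary for integrands converging to area.

The sum in \eqref{e.mns} is built into the method of \cite{MNS}. There \eqref{e.weyl} is differentiated along a finite dimensional family of metrics. Since $\om_p$ is only a Lipschitz function of the metric, this controls a convex combination of its derivatives at nearby metrics, and gives no information on a single one of them. Moreover, Song and Zhou \cite{SZ} showed that generic metrics have sequences of minimal hypersurfaces which concentrate on any given stable one. To our knowledge it has remained open whether a generic metric has even one sequence of minimal hypersurfaces which equidistribute individually. We prove that it does.

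\begin{thm}\label{t.main}
Let $M^{n+1}$ be a closed connected manifold, $3\le n+1\le7$. For a $C^\infty$-generic metric $g$ on $M$ there is a sequence of connected, smooth, closed, embedded minimal hypersurfaces $\Si_j$ such that
\begin{equation}\label{e.main}
\lim_{j\to\infty}\frac1{\area(\Si_j)}\int_{\Si_j}f=\frac1{\vol(M)}\int_Mf\qquad\text{for all }f\in C^0(M).
\end{equation}
More generally, for every continuous symmetric $2$-tensor $h$,
\begin{equation}\label{e.main2}
\lim_{j\to\infty}\frac1{\area(\Si_j)}\int_{\Si_j}\tr_{\Si_j}h=\frac n{n+1}\,\frac1{\vol(M)}\int_M\tr_gh .
\end{equation}
\end{thm}

No curvature or dynamical hypothesis is needed. Theorem \ref{t.main} follows from three further results.

The first concerns the $\ve$-phase-transition spectrum $c_\ve(p)$ of $(M,g)$. Given a family of metrics $\{g_t\}_{t\in P}$, let $c^P_\ve(p)$ be the min-max value obtained when each member of a $p$-sweepout may be measured with its own metric $g_t$, with $t$ depending continuously on the member (see Section \ref{s.spec}). For a single hypersurface this freedom can reduce the area by a definite factor. For a whole sweepout it gains very little.

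\begin{thm}\label{t.ineq}
Let $(M^{n+1},g)$ be closed, $n\ge2$. Let $\{g_t\}_{t\in P}$ be a smooth family of metrics, parametrized by a closed manifold and containing $g$. Assume that $dv_{g_t}=dv_g$ and $\|g_t\|_{C^1}\le\Lambda$ for all $t$. There is a constant $C_0=C_0(M,g,\Lambda)$ such that, for every $p$ and all sufficiently small $\ve>0$,
\[
c_\ve(p)-C_0\big(1+\sqrt{c_\ve(p)}\big)\le c^P_\ve(p)\le c_\ve(p).
\]
\end{thm}

The second is an effective form of Theorem \ref{t.main}, for a small perturbation of an arbitrary metric. The terminology is explained in Section \ref{s.var}.

\begin{thm}\label{t.eff}
Let $(M^{n+1},g)$ be closed and connected, $n\ge2$. Let $k\ge5$ and $m=k+n+1$. There is $C=C(M,g,k)$ with the following property. For every sufficiently large $p$ there are a smooth metric $g_p$ and a minimal hypersurface with multiplicities $V_p$ in $(M,g_p)$, of index at most $p$, such that
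\[
\|g_p-g\|_{C^k}\le C\om_p^{-1/4},\qquad |\bM(V_p)-\om_p|\le C\om_p^{1/2},
\]
and, for every smooth symmetric $2$-tensor $h$,
\begin{equation}\label{e.eff}
\Big|\frac1{\bM(V_p)}\int\tr_\Pi h\,dV_p-\frac n{n+1}\,\frac1{\vol(M,g)}\int_M\tr_gh\,dv_g\Big|\le C\om_p^{-1/4}\|h\|_{C^m}.
\end{equation}
Here $\om_p=\om_p(M,g)$.
\end{thm}

The third says that equidistribution in the sense of \eqref{e.main2} forces connectedness.

\begin{thm}\label{t.conn}
Let $M^{n+1}$ be closed and connected, $3\le n+1\le7$, and let $g_j\to g$ in $C^5$. Let $V_j$ be minimal hypersurfaces with multiplicities in $(M,g_j)$ which equidistribute in the sense of Definition \ref{d.equi}, and let $\Si_j=\spt V_j$. Then for all large $j$ the hypersurface $\Si_j$ is connected, it meets every closed embedded minimal hypersurface of $(M,g_j)$, and $\pi_1(\Si_j)\to\pi_1(M)$ is onto. Moreover, the index of $\Si_j\cap O$ tends to infinity for every non-empty open set $O\subset M$.
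\end{thm}

In particular, a generic metric has a connected embedded minimal hypersurface which carries the whole fundamental group and meets every other closed embedded minimal hypersurface.

The main idea is to treat the metric as one of the variables of the min-max problem, instead of differentiating $\om_p$ with respect to it. Criticality in the function variable is the Allen--Cahn equation. Criticality in the metric variable says that the stress tensor of \emph{this one solution} is nearly isotropic. A divergence-free isotropic stress is a constant multiple of the metric, and this gives equidistribution. Theorem \ref{t.ineq} is used to show that such a critical point exists.

Several ingredients come from earlier work. The observation that a continuously varying min-max value cannot stay in a null set is the mechanism of the closing lemmas in \cite{Iri,IMN}. Min-max in the base and the fibre simultaneously is familiar from generating functions in symplectic topology \cite{Vit}. The proof of Theorem \ref{t.ineq} combines the cutting and pasting of \cite{LMN} with the gluing of phase transitions by truncation used in \cite{Dey1,Dey2}. Its new step is a way of shearing a function inside a cube which depends continuously on the shear. In Theorem \ref{t.conn} we place a stable hypersurface between two disjoint minimal ones, as in the strong halfspace theorem \cite{HM}.

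We do not prove that $V_p$ realizes a width of $g_p$ exactly, nor that it has multiplicity one. Thus it remains open whether the hypersurfaces which realize the volume spectrum equidistribute. Connectedness uses the stable Bernstein theorem, which for $n+1=7$ is the recent result \cite{HLW}. Theorems \ref{t.ineq} and \ref{t.eff} do not use it.

\section{Notation and Preliminaries}

We write $d=n+1\geq 3$. Norms of tensors are taken with respect to the fixed metric $g$. The value of a constant $C$ may change from line to line.

\subsection{Minimal hypersurfaces and equidistribution}\label{s.var}

An $n$-varifold $V$ is a measure on the bundle of hyperplanes $\Pi\subset T_xM$. We write $\|V\|$ for its weight, $\bM(V)$ for its mass, and $\nu$ for a unit normal to $\Pi$. If $h$ is a symmetric $2$-tensor, then $\tr_\Pi h=\tr h-h(\nu,\nu)$ is its trace on $\Pi$. Normals and traces in an integral against $V$ refer to the metric in which $V$ is considered. The varifold $V$ is stationary for a metric $g'$ if
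\begin{equation}\label{e.stat}
\int\tr_\Pi(\cL_Xg')\,dV=0\qquad\text{for every vector field }X.
\end{equation}

A \emph{minimal hypersurface with multiplicities} is a stationary integral $n$-varifold whose support is a smooth embedded hypersurface outside a closed set of Hausdorff dimension at most $n-7$. Its index is the Morse index of the regular part of its support. If $d\le7$, it is a finite sum of disjoint, connected, smooth, closed, embedded minimal hypersurfaces with positive integer coefficients.

\begin{defn}\label{d.equi}
Let $g_j\to g$. Non-zero varifolds $V_j$ in $(M,g_j)$ \emph{equidistribute} if, for every continuous symmetric $2$-tensor $h$,
\[
\lim_{j\to\infty}\frac1{\bM(V_j)}\int\tr_\Pi h\,dV_j=\frac n{n+1}\,\frac1{\vol(M,g)}\int_M\tr_gh\,dv_g.
\]
\end{defn}

Taking $h=fg$ shows that $\|V_j\|/\bM(V_j)$ then converges to the normalized volume measure.

We will use the following curvature estimate. Let $3\le d\le7$, and let $\Gamma$ be a two-sided stable minimal hypersurface, properly embedded in a small ball $B_r(x)$, for a metric which is $C^5$-close to $g$. Then
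\begin{equation}\label{e.curv}
|A_\Gamma|\le C/r\quad\text{on }\Gamma\cap B_{3r/4}(x),
\end{equation}
with $C=C(M,g)$. No area bound is assumed. For $d=3$ this is \cite{Sch}. For $d=4,5,6,7$ it follows by the usual point-picking argument from the flatness of complete two-sided stable minimal hypersurfaces in $\R^d$, proved in \cite{CL}, \cite{CLMS}, \cite{Maz} and \cite{HLW} respectively.

\subsection{The phase-transition spectrum}\label{s.spec}

Fix a smooth even function $W$ with $W(s)=\frac9{32}(1-s^2)^2$ on $[-2,2]$, such that $W'>0$ on $(1,\infty)$ and $W''$ is a positive constant near infinity. The factor is chosen so that $\int_{-1}^1\sqrt{2W}=1$. The Allen--Cahn energy of $u\in H^1(M)$ is
\[
E_{\ve,g}(u)=\int_M\Big(\frac\ve2|\nabla u|_g^2+\frac{W(u)}\ve\Big)dv_g .
\]
Its critical points are smooth and satisfy $|u|\le1$.

Let $\cX=(H^1(M)\setminus\{0\})/\{\pm1\}$, and let $\lambda\in H^1(\cX;\Z_2)$ be the class of the double cover. For a closed manifold $P$ we also write $\lambda$ for its pull-back to $\cX\times P$. If $\cF$ is a continuous function on $\cX$ or on $\cX\times P$, we put
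\[
\mu_p(\cF)=\inf\big\{a:\ \lambda^p\ne0\text{ in }H^p(\{\cF<a\};\Z_2)\big\}.
\]
This number is monotone in $\cF$, and $|\mu_p(\cF)-\mu_p(\cF')|\le\sup|\cF-\cF'|$.

The $\ve$-phase-transition spectrum of \cite{GG1} is $c_\ve(p)=\mu_p(E_{\ve,g})$. This agrees with the definition by odd maps from finite complexes used in \cite{Dey1}, because a $\Z_2$-cohomology class is non-zero exactly when it is non-zero on some singular cycle. By truncation, $c_\ve(p)$ does not depend on the values of $W$ outside $[-1,1]$. With our normalization, \cite{Gua,GG1,Dey2} give
\begin{equation}\label{e.limit}
\lim_{\ve\to0}c_\ve(p)=\om_p .
\end{equation}

Now let $\{g_t\}_{t\in P}$ be a smooth family of metrics with $dv_{g_t}=dv_g$. Define
\[
E^P_\ve([u],t)=E_{\ve,g_t}(u),\qquad c^P_\ve(p)=\mu_p(E^P_\ve).
\]
The energy of the zero function is $e_\ve=W(0)\vol(M,g)/\ve$ for all $t$, and $e_\ve\to\infty$ as $\ve\to0$.

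\begin{lem}\label{l.minmax}
Let $\psi\in C^\infty(P)$ and $\cF=E^P_\ve-\psi$.
\begin{itemize}
\item[(i)] If $\mu_p(\cF)+\max\psi<e_\ve$, then $\cF$ has a critical point of Morse index at most $p$ at the level $\mu_p(\cF)$.
\item[(ii)] The set of critical values of $\cF$ has measure zero.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $\mu=\mu_p(\cF)$. Since $W''$ is bounded, $\cF$ is of class $C^2$. For small $\delta>0$ the set $\{\cF\le\mu+3\delta\}$ stays away from $u=0$, so it is complete. It is bounded, because $W$ grows quadratically. The derivative in $u$ is a linear isomorphism, depending continuously on $t$, plus a compact map. Hence $\cF$ satisfies the Palais--Smale condition on this set, and its Hessians are Fredholm.

Suppose that the assertion fails. After decreasing $\delta$, all critical points with values in $[\mu-3\delta,\mu+3\delta]$ have index greater than $p$. The Marino--Prodi theorem \cite{MP} gives an arbitrarily $C^2$-small perturbation $\cF'$, still satisfying the Palais--Smale condition, whose critical points with values in $[\mu-2\delta,\mu+2\delta]$ are non-degenerate and have index greater than $p$. Choose regular values $a_\pm$ of $\cF'$ close to $\mu\pm\delta$. By Morse theory \cite{Cha}, the set $\{\cF'\le a_+\}$ is obtained from $\{\cF'\le a_-\}$, up to homotopy, by attaching cells of dimension greater than $p$. So restriction from the first set to the second is injective on $H^p$. But $\lambda^p$ is non-zero on the first set and zero on the second, a contradiction.

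(ii) In a chart of $P$, the critical points are the zeros of
\[
(u,t)\longmapsto\big(-\ve\Delta_{g_t}u+\ve^{-1}W'(u),\ \partial_t\cF\big).
\]
This is a smooth Fredholm map from $C^{2,\alpha}(M)\times\R^{\dim P}$ to $C^{0,\alpha}(M)\times\R^{\dim P}$. By the implicit function theorem, its zero set is covered by countably many smooth finite dimensional submanifolds. The restriction of $\cF$ to each of them is smooth, so Sard's theorem applies.
\end{proof}

\subsection{Limits of solutions of the Allen--Cahn equation}

\begin{thm}[\cite{HT,Ton,TW,Wic,Gua,Gas,Hie}]\label{t.ac}
Let $g_i\to g_\infty$ smoothly and $\ve_i\to0$. Let $u_i$ be critical points of $E_{\ve_i,g_i}$ with bounded energy and Morse index at most $p$. After passing to a subsequence, there is a minimal hypersurface with multiplicities $V$ in $(M,g_\infty)$, of index at most $p$, such that $E_{\ve_i,g_i}(u_i)\to\bM(V)$ and
\begin{equation}\label{e.stress}
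\int_M\ve_i\,h(\nabla^{g_i}u_i,\nabla^{g_i}u_i)\,dv_{g_i}\longrightarrow\int h(\nu,\nu)\,dV
\end{equation}
for every continuous symmetric $2$-tensor $h$.
\end{thm}

The convergence \eqref{e.stress} is the varifold convergence of \cite{HT} combined with the equipartition of energy proved there. The regularity is due to \cite{Ton,TW,Wic,Gua} and the index bound to \cite{Gas,Hie}.

\begin{rmk}
These references state the theorem for a constant sequence of metrics, and their proofs apply without change to a smoothly convergent one. The monotonicity formula, the discrepancy estimate and the stability inequality concern a single solution, and their constants depend on the metric only through local bounds. Integrality and the absence of classical singularities are proved by blowing up, so the metrics already vary in those steps. The regularity theorem of \cite{Wic} is applied only to the limit, in the single metric $g_\infty$. The index bound passes the second variation to the limit, and this involves finitely many derivatives of the metrics. The theory is used with varying metrics in \cite{CM}, for example.
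\end{rmk}

\section{Proof of Theorem \ref{t.ineq}}

The upper bound follows by restricting to a slice $\cX\times\{t\}$ on which $g_t=g$. For the lower bound we construct an odd operator, depending continuously on $t$, which converts $g_t$-energy into $g$-energy with a small loss. The proof is divided into three parts.

\medskip
\textbf{Part 1.} We first treat constant metrics on a cube $Q=[0,\delta]^d$. Let $\mathcal P$ be the space of positive definite symmetric $d\times d$ matrices of determinant one. For $G\in\mathcal P$ and $\Omega\subset\R^d$, write
\[
E_G(u;\Omega)=\int_\Omega\Big(\frac\ve2\langle G^{-1}Du,Du\rangle+\frac{W(u)}\ve\Big)dy .
\]
We call a matrix a \emph{shear} if it is upper or lower triangular with all diagonal entries equal to $1$.

\begin{clm}\label{c.factor}
There are shears $U_1,\dots,U_l$, depending continuously on $(G,G')\in\mathcal P\times\mathcal P$, whose product $B=U_1\cdots U_l$ satisfies $B^{\mathsf T}GB=G'$.
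\end{clm}

\begin{proof}
The inverse of a shear is a shear, so it suffices to treat $G'=I$. The Cholesky decomposition gives $G=U^{\mathsf T}D^2U$, where $U$ is a shear and $D$ is a positive diagonal matrix of determinant one, both continuous in $G$. Take $B=U^{-1}D^{-1}$. The matrix $D^{-1}$ is a product of $d-1$ matrices which act as $\operatorname{diag}(s,s^{-1})$ on two consecutive coordinates, with $s>0$ continuous in $D$. Finally, by Whitehead's identity, $\operatorname{diag}(s,s^{-1})=J(s)J(-1)$, where
\[
J(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-s^{-1}&1\end{pmatrix}\begin{pmatrix}1&s\\0&1\end{pmatrix}=\begin{pmatrix}0&s\\-s^{-1}&0\end{pmatrix}.\qedhere
\]
\end{proof}

\begin{clm}\label{c.cube}
Let $\cK\subset\mathcal P$ be compact. For all $\ve,\delta>0$ there are odd maps $R_{G,G'}:H^1(Q)\to H^1_0(Q)$, jointly continuous in $(G,G',u)\in\cK\times\cK\times H^1(Q)$, such that
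\[
E_{G'}(R_{G,G'}u;Q)\le E_G(u;Q)+C\delta^n .
\]
The constant $C$ depends only on $\cK$ and $d$.
\end{clm}

\begin{proof}
Let $w=\min\{1,\dist(\cdot,\partial Q)/\ve\}$. Its energy density is at most $C/\ve$, and it vanishes outside a set of volume at most $2d\,\ve\delta^n$. So $E_G(w;Q)\le C\delta^n$, uniformly for $G$ in a compact subset of $\mathcal P$. Define
\[
\cT u=\max\{-w,\min\{u,w\}\}.
\]
The map $\cT:H^1(Q)\to H^1_0(Q)$ is odd and continuous. At almost every point, the value and the gradient of $\cT u$ are those of one of the functions $u,w,-w$. Therefore
\begin{equation}\label{e.trunc}
E_G(\cT u;Q)\le E_G(u;Q)+C\delta^n .
\end{equation}

Since $\cT u$ vanishes on $\partial Q$, it extends to a $\delta\Z^d$-periodic function in $H^1_{\rm loc}(\R^d)$. For a shear $U$, put
\[
R_Uu=(\cT u)\circ U\big|_Q .
\]
This is odd in $u$ and jointly continuous in $(U,u)$. Because $U$ is triangular with unit diagonal, the map $y\mapsto Uy$ is a bijection from $[0,\delta)^d$ to $\R^d/\delta\Z^d$; one solves for the coordinates of $y$ one at a time. So $UQ$ is a fundamental domain for $\delta\Z^d$, up to a null set. Changing variables and using periodicity, we get
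\[
E_{U^{\mathsf T}GU}(R_Uu;Q)=E_G(\cT u;UQ)=E_G(\cT u;Q)\le E_G(u;Q)+C\delta^n .
\]

With the shears of Claim \ref{c.factor}, set $R_{G,G'}=\cT\circ R_{U_l}\circ\dots\circ R_{U_1}$. The intermediate metrics $(U_1\cdots U_i)^{\mathsf T}G(U_1\cdots U_i)$ stay in a compact subset of $\mathcal P$, and the last of them is $G'$. Applying the preceding inequality $l$ times, and then \eqref{e.trunc}, proves the claim.
\end{proof}

\textbf{Part 2.} Next we tile $M$ by cubes on which the volume form is standard. Take a smooth triangulation of $M$. In barycentric coordinates $x_0,\dots,x_d$, each simplex is the union of the $d+1$ sets $\{x_i=\max_jx_j\}$. The functions $x_j/x_i$, $j\ne i$, map the $i$-th set diffeomorphically onto $[0,1]^d$. Thus $M$ is a finite union of smoothly embedded closed cubes with disjoint interiors.

Let $\rho(y)\,dy$ be the volume form of $g$ on one of these cubes, and let $\rho_i(y_1,\dots,y_i)$ be the integral of $\rho$ over the last $d-i$ variables. Knothe's map, with components
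\[
y\longmapsto\frac{\int_0^{y_i}\rho_i(y_1,\dots,y_{i-1},s)\,ds}{\int_0^1\rho_i(y_1,\dots,y_{i-1},s)\,ds},\qquad i=1,\dots,d,
\]
is a diffeomorphism of $[0,1]^d$ with Jacobian $\rho/\int\rho$. Composing it with a dilation, we obtain coordinates in which the piece is a Euclidean cube and $dv_g=dy$. These coordinates depend only on $(M,g)$. In them, the matrices of $g$ and of all the $g_t$ have determinant one. They lie in a compact set $\cK\subset\mathcal P$ and are uniformly Lipschitz, with bounds depending only on $M$, $g$ and $\Lambda$.

Let $K\ge1$ be an integer, and divide each cube into $K^d$ equal cubes $Q$. Let $G_Q(t)$ and $G_Q$ be the matrices of $g_t$ and $g$ at the centre of $Q$. Define $R_tu\in H^1(M)$ by
\[
(R_tu)|_Q=R_{G_Q(t),G_Q}(u|_Q).
\]
The pieces fit together because each vanishes on $\partial Q$. The map $(u,t)\mapsto R_tu$ is continuous, and it is odd in $u$.

Replacing $g_t$ by $G_Q(t)$, or $g$ by $G_Q$, changes the energy on $Q$ by a factor of at most $1+C/K$. There are at most $CK^d$ cubes, and the error in Claim \ref{c.cube} is at most $CK^{-n}$ on each. Summing over the cubes gives
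\begin{equation}\label{e.R}
E_{\ve,g}(R_tu)\le\Big(1+\frac CK\Big)E_{\ve,g_t}(u)+CK,
\end{equation}
where $C=C(M,g,\Lambda)$.

\medskip
\textbf{Part 3.} Write $c=c_\ve(p)$ and take $K=\lceil\sqrt{c+1}\,\rceil$. Let $c^P_\ve(p)<a<c^P_\ve(p)+1$, so that $a<c+1$. By \eqref{e.R}, there is $C_0=C_0(M,g,\Lambda)$ such that
\[
E_{\ve,g_t}(u)<a\quad\Longrightarrow\quad E_{\ve,g}(R_tu)<a':=a+C_0(1+\sqrt c).
\]
By \eqref{e.limit}, we have $a'<e_\ve$ when $\ve$ is small. In that case $R_tu\neq0$ whenever $E_{\ve,g_t}(u)<a$, and $([u],t)\mapsto[R_tu]$ is a continuous map
\[
\{E^P_\ve<a\}\longrightarrow\{E_{\ve,g}<a'\}\subset\cX .
\]
It lifts to an odd map of the double covers, so it pulls $\lambda$ back to $\lambda$. As $\lambda^p$ is non-zero on its domain, it is non-zero on its target. Hence $c\le a'$. Letting $a$ decrease to $c^P_\ve(p)$ proves Theorem \ref{t.ineq}. \qed

\section{Proof of Theorem \ref{t.eff}}

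Let $p$ be so large that $\om_p\ge1$, and put $\tau=\om_p^{-1/4}$. In this section the constants depend only on $M$, $g$ and $k$. The proof is divided into four parts.

\medskip
\textbf{Part 1.} We define the family of metrics. Let $\mathcal B$ be the Hilbert space of $g$-traceless symmetric $2$-tensors of Sobolev class $H^m$. We identify its elements with endomorphisms by means of $g$. Since $m>k+d/2$, the inclusion of $\mathcal B$ in $C^k$ is compact. Choose an orthonormal basis $\{b_i\}$ of $\mathcal B$ consisting of smooth tensors, and let $\mathcal B_N$ be the span of $b_1,\dots,b_N$. By compactness we can fix $N$, depending on $p$, such that
\begin{equation}\label{e.tail}
\|b\|_{C^0}\le\tau\|b\|_{H^m}\qquad\text{for all }b\in\mathcal B\text{ orthogonal to }\mathcal B_N.
\end{equation}
Let $P=S^N\subset\R^{N+1}$. For $t\in P$ define
\[
\beta_t=\tau\sum_{i=1}^Nt_ib_i,\qquad g_t=g(e^{\beta_t}\,\cdot\,,\cdot).
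\]
Since $\tr\beta_t=0$, we have $dv_{g_t}=dv_g$. Since $\|\beta_t\|_{H^m}\le\tau$, we have
\begin{equation}\label{e.close}
\|g_t-g\|_{C^k}\le C\tau .
\end{equation}
At the north pole $t^0=(0,\dots,0,1)$ we have $g_{t^0}=g$. By \eqref{e.close}, Theorem \ref{t.ineq} applies with a constant $C_0$ which is independent of $p$ and $N$.

Fix a smooth function $\chi_0:\R\to[0,1]$ with $\chi_0(1)=1$ and support in $[\frac12,2]$. Let $\chi(t)=\chi_0(t_{N+1})$. On the upper hemisphere we use $t_1,\dots,t_N$ as coordinates. In these coordinates $|D\chi|\le C$, with $C$ independent of $N$.

\medskip
\textbf{Part 2.} Let $H=3C_0\sqrt{\om_p}=3C_0\tau^2\om_p$. For $s\in[0,1]$, consider the function
\[
\cF_s([u],t)=E_{\ve,g_t}(u)-sH\chi(t)\qquad\text{on }\cX\times P.
\]

\begin{clm}\label{c.crit}
For all sufficiently small $\ve$ there are $s\in[0,1]$ and a critical point $([u],t)$ of $\cF_s$, of Morse index at most $p$, such that $t\in\spt\chi$ and
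\begin{equation}\label{e.energy}
|E_{\ve,g_t}(u)-c_\ve(p)|\le2H .
\end{equation}
\end{clm}

\begin{proof}
Put $\mu(s)=\mu_p(\cF_s)$. This function is non-increasing and $H$-Lipschitz. For small $\ve$ we have $c_\ve(p)\le2\om_p$, and so $C_0(1+\sqrt{c_\ve(p)})<H$. Theorem \ref{t.ineq} then gives
\[
c_\ve(p)-H<\mu(0)\le c_\ve(p).
\]
On the slice $\cX\times\{t^0\}$ we have $\cF_1=E_{\ve,g}-H$. Therefore
\[
\mu(1)\le c_\ve(p)-H<\mu(0).
\]
Hence the image of $\mu$ is an interval of positive length. By Lemma \ref{l.minmax}(ii), we can choose $s$ so that $\mu(s)$ is not a critical value of $\cF_0$.

For small $\ve$ we have $\mu(s)+H<e_\ve$. So Lemma \ref{l.minmax}(i) provides a critical point $([u],t)$ of $\cF_s$, at the level $\mu(s)$, with index at most $p$. If $t\notin\spt\chi$, then $\cF_s=\cF_0$ near this point, and $\mu(s)$ would be a critical value of $\cF_0$. Thus $t\in\spt\chi$. Finally, \eqref{e.energy} follows from $c_\ve(p)-2H\le\mu(s)\le c_\ve(p)$ and $E_{\ve,g_t}(u)=\mu(s)+sH\chi(t)$.
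\end{proof}

\textbf{Part 3.} Let $([u],t)$ be given by Claim \ref{c.crit}. Then $u$ is a critical point of $E_{\ve,g_t}$. Its Morse index is at most $p$, because its Hessian is the restriction of the Hessian of $\cF_s$ to the $u$-directions. By \eqref{e.energy} and \eqref{e.close},
\begin{equation}\label{e.dir}
\int_M\ve|\nabla u|^2\,dv_g\le C\om_p ,
\end{equation}
where $\nabla$ denotes the gradient for $g$.

We now use criticality in $t$. As the volume form does not depend on $t$,
\[
E_{\ve,g_t}(u)=\int_M\Big(\frac\ve2\,g(e^{-\beta_t}\nabla u,\nabla u)+\frac{W(u)}\ve\Big)dv_g .
\]
Let $v\in\R^N$ be a unit vector and $b=\sum v_ib_i$. Since $t\in\spt\chi$, we can differentiate in the coordinate direction $v$. We have $\partial_v\beta_t=\tau b$, and hence
\[
\big\|\partial_v\big(e^{-\beta_t}\big)+\tau b\big\|_{C^0}\le C\tau^2 .
\]
The equation $\partial_v\cF_s=0$, together with \eqref{e.dir}, gives
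\[
\frac\tau2\Big|\int_M\ve\,b(\nabla u,\nabla u)\,dv_g\Big|\le H|D\chi|+C\tau^2\om_p\le C\tau^2\om_p .
\]
This proves the estimate
\begin{equation}\label{e.iso}
\Big|\int_M\ve\,b(\nabla u,\nabla u)\,dv_g\Big|\le C\tau\om_p\|b\|_{H^m}
\end{equation}
for $b\in\mathcal B_N$. For $b$ orthogonal to $\mathcal B_N$ it follows from \eqref{e.tail} and \eqref{e.dir}. So it holds for all $b\in\mathcal B$. By \eqref{e.close} and \eqref{e.dir}, it remains true when $\nabla$ is replaced by $\nabla^{g_t}$.

Now let $\ve\to0$, keeping $p$ and $N$ fixed. Along a subsequence the parameters $t$ converge in $P$, so the metrics $g_t$ converge smoothly to a member $g_p$ of the family. Theorem \ref{t.ac} yields a minimal hypersurface with multiplicities $V_p$ in $(M,g_p)$, of index at most $p$. From \eqref{e.close}, \eqref{e.energy} and \eqref{e.limit} we get
\[
\|g_p-g\|_{C^k}\le C\tau,\qquad|\bM(V_p)-\om_p|\le2H=6C_0\om_p^{1/2}.
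\]
In particular $\frac12\om_p\le\bM(V_p)\le2\om_p$ for large $p$. From \eqref{e.iso} and \eqref{e.stress} we get
\begin{equation}\label{e.isoV}
\Big|\int b(\nu,\nu)\,dV_p\Big|\le C\tau\om_p\|b\|_{H^m}\qquad\text{for all }b\in\mathcal B .
\end{equation}

\textbf{Part 4.} It remains to deduce \eqref{e.eff}. Let $h$ be a smooth symmetric $2$-tensor, and let $h^\circ$ be its $g$-traceless part. With the trace and the normal on the varifold taken in the metric $g_p$,
\[
\tr_\Pi h=\frac n{n+1}\tr_gh-h^\circ(\nu,\nu)+O(\tau\|h\|_{C^0}).
\]
So \eqref{e.isoV} implies
\begin{equation}\label{e.reduce}
\Big|\int\tr_\Pi h\,dV_p-\frac n{n+1}\int\tr_gh\,d\|V_p\|\Big|\le C\tau\om_p\|h\|_{H^m}.
\end{equation}

Let $f\in C^\infty(M)$ have mean value $\bar f$ with respect to $dv_g$. As $M$ is connected, we can solve $\Delta_g\phi=f-\bar f$ with $\|\phi\|_{H^{m+2}}\le C\|f\|_{H^m}$. Put $X=\nabla\phi$. Then $\frac12\cL_Xg=\nabla^2\phi$ and
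\[
\|\cL_Xg_p-\cL_Xg\|_{C^0}\le C\tau\|X\|_{C^1}\le C\tau\|f\|_{H^m}.
\]
Since $V_p$ is stationary for $g_p$, equation \eqref{e.stat} gives
\[
\Big|\int\tr_\Pi(\nabla^2\phi)\,dV_p\Big|\le C\tau\om_p\|f\|_{H^m}.
\]
Applying \eqref{e.reduce} to the tensor $\nabla^2\phi$, whose trace is $f-\bar f$, we obtain
\begin{equation}\label{e.weight}
\Big|\int f\,d\|V_p\|-\bar f\,\bM(V_p)\Big|\le C\tau\om_p\|f\|_{H^m}.
\end{equation}
Finally, combine \eqref{e.reduce} with \eqref{e.weight} for $f=\tr_gh$, and divide by $\bM(V_p)$. This gives \eqref{e.eff} and proves Theorem \ref{t.eff}. \qed

\section{Proof of Theorem \ref{t.conn}}

Balls are taken with respect to $g$. Fix $r>0$ so small that \eqref{e.curv} holds and that balls of radius at most $4r$ are convex discs. A connected, properly embedded hypersurface in such a ball divides it into exactly two components; in particular it is two-sided.

The first claim rests on the following fact. An isotropic stress exerts a force across every hypersurface, whereas $V_j$ exerts no force across a hypersurface which it does not cross.

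\begin{clm}\label{c.wall}
For all large $j$ and all $x\in M$, there is no connected stable $g_j$-minimal hypersurface $\Gamma$, properly embedded in $B_r(x)$ and meeting $B_{r/2}(x)$, which is either disjoint from $\Si_j$ or a component of $\Si_j\cap B_r(x)$.
\end{clm}

\begin{proof}
Suppose that such $x_j$ and $\Gamma_j$ exist along a subsequence. Choose $y_j\in\Gamma_j\cap B_{r/2}(x_j)$. We may assume that $y_j\to y$ and that the tangent planes of $\Gamma_j$ at $y_j$ converge. By \eqref{e.curv}, there is a coordinate cylinder $\cC$ centred at $y$, independent of $j$, in which the sheet of $\Gamma_j$ through $y_j$ is a graph $D_j$ over the whole base. After passing to a further subsequence, $D_j$ converges in $C^1$ to a graph $D$ through $y$. Let $\cC_j^+$ and $\cC^+$ be the open parts of $\cC$ above $D_j$ and $D$.

The graph $D_j$ is either disjoint from $\Si_j$ or a component of $\Si_j\cap\cC$. In both cases $\Si_j\cap\cC_j^+$ is a union of components of $\Si_j\cap\cC$. So the restriction of $V_j$ to $\cC_j^+$ is stationary in $\cC$. That is,
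\[
\frac1{\bM(V_j)}\int_{\cC_j^+}\tr_\Pi(\cL_Xg_j)\,dV_j=0
\]
for every vector field $X$ with compact support in $\cC$.

The measures $\|V_j\|/\bM(V_j)$ converge to the normalized volume measure, which does not charge $D$. We may therefore approximate the characteristic function of $\cC^+$ by continuous functions and pass to the limit using Definition \ref{d.equi}. The result is
\[
\int_{\cC^+}\operatorname{div}_gX\,dv_g=0 .
\]
By the divergence theorem, this fails for any $X$ with non-zero flux through $D$.
\end{proof}

\begin{clm}\label{c.local}
For all large $j$ the following holds. If $Z\supset\Si_j$ is a smooth closed embedded $g_j$-minimal hypersurface and $x\in M$, then at most one component of $Z\cap B_r(x)$ meets $B_{r/2}(x)$.
\end{clm}

\begin{proof}
Write $B=B_r(x)$ and $B'=B_{r/2}(x)$. Suppose that two components $Z^1,Z^2$ of $Z\cap B$ meet $B'$. Let $F^1$ be the side of $Z^1$ in $B$ which does not contain $Z^2$, and let $F^2$ be the side of $Z^2$ which does not contain $Z^1$. Let $U$ be the component of $B\setminus Z$ which is adjacent to $Z^1$ and lies outside $F^1$. The sets $F^1$, $U$ and $F^2$ are pairwise disjoint.

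Minimize the $g_j$-perimeter in $B$ among the sets $F$ with $F^1\subset F\subset F^1\cup U$, up to null sets. A minimizer $F$ exists by compactness, since $F^1$ has finite perimeter. It contains $F^1\cap B'$ and is disjoint from $F^2\cap B'$, and both these sets have positive volume. Hence $\partial F$ meets $B'$.

The obstacles are bounded by smooth minimal hypersurfaces, and these are area minimizing in small balls. Thus, in a small ball, forcing a competitor to respect the obstacles does not increase its perimeter. It follows that $F$ is locally perimeter minimizing without constraint. As $d\le7$, its boundary in $B$ is a smooth, properly embedded minimal hypersurface.

Let $\Gamma$ be a component of $\partial F\cap B$ which meets $B'$. By the strong maximum principle, either $\Gamma\subset U$ or $\Gamma$ is a component of $Z\cap B$. In the first case $\Gamma$ is stable, because all small compactly supported variations are admissible. In the second case the variations directed into $U$ are admissible. This again gives stability, since the second variation takes the same value on a function and on its absolute value. In both cases $\Gamma$ is disjoint from $\Si_j$ or is a component of $\Si_j\cap B$. This contradicts Claim \ref{c.wall}.
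\end{proof}

By equidistribution, for large $j$ every ball of radius $r/10$ meets $\Si_j$. Let $Z$ be as in Claim \ref{c.local}, and let $\gamma$ be a path in $M$ with endpoints in $Z$. Divide $\gamma$ into arcs of diameter less than $r/10$. Move each interior division point by less than $r/10$ to a point of $Z$. This produces points $y_0,\dots,y_l\in Z$ with $y_{i+1}\in B_{r/2}(y_i)$. By Claim \ref{c.local}, the points $y_i$ and $y_{i+1}$ can be joined in $Z\cap B_r(y_i)$. Since small balls are contractible, $\gamma$ is homotopic with fixed endpoints to a path in $Z$. Thus $Z$ is connected and $\pi_1(Z)\to\pi_1(M)$ is onto.

Taking $Z=\Si_j$ proves that $\Si_j$ is connected and carries $\pi_1(M)$. If a closed embedded $g_j$-minimal hypersurface $\Si'$ were disjoint from $\Si_j$, then $Z=\Si_j\cup\Si'$ would be disconnected, which is impossible.

Finally, let $O$ be a non-empty open set and $I\geq1$. Take $r$ so small that $O$ contains $I$ disjoint balls $B_r(x_i)$. For large $j$, some component of $\Si_j\cap B_r(x_i)$ meets $B_{r/2}(x_i)$, and it is unstable by Claim \ref{c.wall}. So the index of $\Si_j\cap O$ is at least $I$. This proves Theorem \ref{t.conn}. \qed

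\section{Proof of Theorem \ref{t.main}}

Let $\{h_i\}$ be a sequence of smooth symmetric $2$-tensors which is dense in the $C^0$ norm. For a metric $g$ and a closed hypersurface $\Si$, define
\[
D_l(g,\Si)=\max_{i\le l}\Big|\frac1{\area_g(\Si)}\int_\Si\tr_\Si h_i-\frac n{n+1}\,\frac1{\vol(M,g)}\int_M\tr_gh_i\,dv_g\Big| .
\]
Let $\cU_l$ be the set of smooth metrics $g$ which admit a connected, smooth, closed, embedded minimal hypersurface $\Si$ with no non-zero Jacobi field and with $D_l(g,\Si)<1/l$. By the implicit function theorem, such a hypersurface persists and varies continuously when the metric is perturbed. Hence $\cU_l$ is open in the $C^\infty$ topology.

\begin{clm}
The set $\cU_l$ is dense.
\end{clm}

\begin{proof}
Let $g$ be a metric. Every $C^\infty$-neighbourhood of $g$ contains all smooth metrics in some $C^k$-ball about $g$, with $k\ge5$. Apply Theorem \ref{t.eff} with this $k$. Since $\om_p\to\infty$, the metrics $g_p$ converge to $g$ in $C^k$. By \eqref{e.eff} and the density of smooth tensors, the $V_p$ equidistribute. By Theorem \ref{t.conn}, $\Si_p=\spt V_p$ is connected for large $p$. So $V_p$ is an integer multiple of $\Si_p$. The multiplicity cancels in \eqref{e.eff}, and therefore $D_l(g_p,\Si_p)\to0$.

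Fix $p$ so large that $g_p$ lies in the given $C^k$-ball and $D_l(g_p,\Si_p)<1/l$. We remove the Jacobi fields as in \cite{IMN}. Let $f$ be a smooth function which equals $\dist_{g_p}(\cdot,\Si_p)^2$ near $\Si_p$. In the metric $e^{2\theta f}g_p$ the hypersurface $\Si_p$ is still minimal and has the same induced metric, while all eigenvalues of its second variation increase by $2n\theta$. So for small $\theta>0$ it has no non-zero Jacobi field. For small $\theta>0$, the metric $e^{2\theta f}g_p$ therefore belongs to $\cU_l$ and to the given neighbourhood of $g$.
\end{proof}

By Baire's theorem, $\bigcap_l\cU_l$ is a dense $G_\delta$ set. A metric $g$ in this set has connected, smooth, closed, embedded minimal hypersurfaces $\Si_j$ with $D_j(g,\Si_j)<1/j$. Then \eqref{e.main2} holds for every $h_i$, and hence for every continuous $h$. Taking $h=fg$ gives \eqref{e.main}. This proves Theorem \ref{t.main}. \qed

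\end{document}
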